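\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,a4wide,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{mainstar}{Main Theorem*}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\bC}{\mathbf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \emph{#2}\par\noindent}

\title{On monotone solutions of the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a monotone solution of the Allen--Cahn equation which connects $-1$ to $1$ and blows down to the cylinder over a minimizing quadratic cone is determined up to translations by \emph{one real number}. In particular it has the rotational symmetries of the cone, and the counterexamples of del Pino, Kowalczyk and Wei to De Giorgi's conjecture are characterized by their behavior at infinity.
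\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The interface between two states of a material is often described by an order parameter that changes its value across a thin layer. The basic model of this kind is the \emph{Allen--Cahn equation}
\begin{equation}\label{AC}
\Delta u=W'(u),\quad |u|<1\quad\text{in }\R^{n+1},\qquad W(u)=\tfrac14(1-u^2)^2 .
\end{equation}
Seen from far away, the \emph{nodal set} $Z=\{u=0\}$ of an energy minimizer looks like an area-minimizing cone. A central problem is to decide how much of $u$ can be recovered from that cone. The answer is known when the cone is a hyperplane, and there are results when it has an isolated singularity. We treat a case in which it is singular along a line.

\subsection{Monotone solutions of the Allen--Cahn equation}
We write points as $(x,y)\in\R^n\times\R$ and consider solutions of \eqref{AC} with
\begin{equation}\label{mono}
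\partial_yu>0,\qquad \lim_{y\to\pm\infty}u(x,y)=\pm1\quad\text{for each }x\in\R^n .
\end{equation}
Their nodal sets are entire graphs, $Z=\{y=F(x)\}$.

In 1978 E. De Giorgi conjectured that monotone solutions are one-dimensional if $n+1\le8$. N. Ghoussoub and C. Gui \cite{GG} proved this in the plane in 1998, and L. Ambrosio and X. Cabr\'e \cite{AmC} in three dimensions in 2000. In 2009 O. Savin \cite{Sa} settled all dimensions $n+1\le 8$ under \eqref{mono}; a proof without the condition on the limits is announced in \cite{OA}. In 2011 M. del Pino, M. Kowalczyk and J. Wei \cite{DKW} found a one-parameter family of counterexamples in $\R^9$. Their nodal sets follow large dilations of the minimal graph of E. Bombieri, E. De Giorgi and E. Giusti \cite{BDG}, and blow down to the cylinder over the Simons cone. Y. Liu, K. Wang and J. Wei \cite{LWW} later obtained counterexamples by a different method.

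Uniqueness theorems are available for solutions asymptotic to the Simons cone itself. X. Cabr\'e \cite{Ca} proved one for saddle solutions, which are symmetric by definition, and S. Lee and L. Sarnataro \cite{LS} recently proved one for global minimizers. Such results do not reach \eqref{mono}, because a non-flat blow-down of a monotone solution is a vertical cylinder and never has an isolated singularity. We know of no earlier answer, even among symmetric solutions, to the following question:
\begin{center}
\emph{Is a counterexample to De Giorgi's conjecture determined by the leading term of its nodal set at infinity, and must it be symmetric?}
\end{center}

We answer it for the quadratic cones
\[
\cC=\{(x',x'')\in\R^{p+1}\times\R^{q+1}:q|x'|^2=p|x''|^2\},\qquad p,q\ge1,\quad n=p+q+2 .
\]
They are area-minimizing exactly when $n\ge9$, or $n=8$ and $p,q\ge2$. In $\R^8$ they are the only singular minimizing hypercones known. Let $\gamma<\gamma'$ be the roots of $b^2-(n-3)b+n-2=0$. Then $1<\gamma\le2$, with $\gamma=2$ for $n=8$.

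\begin{main}
Let $\cC$ be a minimizing quadratic cone. Let $u$ satisfy \eqref{AC} and \eqref{mono}, and suppose that $Z/\rho_j\to\cC\times\R$ locally in Hausdorff distance for one sequence $\rho_j\to\infty$. Then:
\begin{enumerate}[(i)]
\item The limit $\alpha(u):=\lim_{\rho\to\infty}\rho^{-1-\gamma}F(\rho,0,\dots,0)$ exists in $\R\setminus\{0\}$.
\item Two such solutions with the same value of $\alpha$ are translates of each other.
\item After a translation, $u$ depends only on $|x'|$, $|x''|$ and $y$. If $p=q$, the translation can be chosen so that in addition $u(x'',x',-y)=-u(x',x'',y)$.
\end{enumerate}
\end{main}

No symmetry, rate of convergence or smallness of $\alpha$ is assumed. In Appendix \ref{app:DKW} we deduce that for $p=q=3$ and small $|\alpha|$ the solutions of \cite{DKW} are the only ones. We do not discuss which other values of $\alpha$ occur.

\subsection{Structure of the proofs}
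The plan comes from the work of S. Eberle, H. Shahgholian and G. S. Weiss \cite{ESW} on global solutions of the obstacle problem. They confine the unknown set to a thin neighborhood of an axis and use this to expand the solution, the decisive term being linear along the axis. They then match that term with a second solution, compare the two although information is missing near the axis, and slide. Here the linear term is the Jacobi field $ay|x|^{-\gamma}$ of $\cC\times\R$.

A vertical translation moves $Z$ by only about $|x|^{-\gamma}$ in the normal direction. This is far less than the width of the layer, and in general less than the deviation of $Z$ from a minimal surface. In section \ref{sec:eq} we therefore derive an equation for $Z$ with an error of almost fifth order. Its cubic term is familiar from the constructions in \cite{DKW,PW}, and second order estimates for nodal sets are due to K. Wang and J. Wei \cite{WW} and to O. Chodosh and C. Mantoulidis \cite{CM}. The estimates of all orders that we need are proved in Appendix \ref{app:reg}.

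In section \ref{sec:first} we locate the axis by studying a horizontal slice, in the spirit of L. Simon's work \cite{Si89} on minimal graphs and using integrability as in \cite{AA,SS}. Section \ref{sec:comp} carries estimates up to the axis. Barriers made of dilated and perturbed Hardt--Simon leaves, as used there, come from G. Sz\'ekelyhidi \cite{Sz} and N. Edelen and G. Sz\'ekelyhidi \cite{ESz}. Section \ref{sec:exp} contains the expansion, based on the separation of variables in \cite{Si94}, and section \ref{sec:neck} describes $Z$ near the axis. In section \ref{sec:slide} we order two nodal sets at infinity, pass from nodal sets to solutions, and finish with the sliding method in the form of \cite{BHM}.

\section{Notation}

For $X=(x,y)$ we put $r=|x|$ and $R=|X|$. The \emph{axis} is $\{r=0\}$. We set
\[
\bC=\cC\times\R,\quad \Gamma=\cC\cap\partial B_1,\quad \kappa=\gamma'-\gamma\ge1,\quad k_0=\tfrac{1+\gamma}2\in(1,\gamma),\quad g(t)=\tanh(t/\sqrt2).
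\]
Constants $c,C>0$ may depend on the solutions under consideration, and $\simeq$ means comparable up to such constants. We write $v=O_\infty(\phi)$ if $r^j|\nabla^jv|\le C_j\phi$ for every $j\geq 0$.

On a hypersurface with unit normal $N$ we let $A=-DN$, $H=\tr A$ and $L=\Delta+|A|^2$. Thus the normal graph of a small function $v$ has mean curvature $H+Lv$ to first order. On $\bC$,
\begin{equation}\label{cL}
L(r^{-\gamma}h)=r^{-\gamma}\cL h,\qquad \cL=\partial_r^2+\frac{1+\kappa}r\partial_r+\frac1{r^2}\Delta_\Gamma+\partial_y^2 .
\end{equation}

\begin{defn}[Regions]
A statement holds \emph{far out} if it holds for all large $R$. It holds \emph{away from the axis} if, for each $\delta>0$, it holds far out in $\{r\ge\delta R\}$ with constants depending on $\delta$.
\end{defn}

\section{Known results and reduction to centered solutions}

\subsection{Known results}
By \cite{AAC}, solutions of \eqref{AC}, \eqref{mono} minimize the energy on bounded sets. By a minimizing boundary we mean the support of the boundary of a locally perimeter-minimizing set.

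\begin{prop}[Known properties]\label{known}
Let $u$ satisfy \eqref{AC}, \eqref{mono}, and let $\cC$ be a minimizing quadratic cone.
\begin{enumerate}[(i)]
\item $1-|u|$ and each derivative of $u$ are bounded by $Ce^{-c\dist(\cdot,Z)}$.
\item If $\rho_j\to\infty$ and $X_j\in\R^{n+1}$, a subsequence of $(Z-X_j)/\rho_j$ converges locally in Hausdorff distance to a minimizing boundary $M$, possibly empty.
\item Near a regular point of $M$ these sets are single graphs, bounded in $C^{1,\theta}$ for some $\theta>0$. At the corresponding points $z\in Z$, with $N$ pointing into $\{u>0\}$, we have $u(z+X)-g(N(z)\cdot X)\to0$ in $C^\infty_{\rm loc}$.
\item Each \emph{blow-down} of $Z$, that is, each limit with $X_j=0$, is a hyperplane or a vertical cylinder over a minimizing cone.
\item If one minimizing boundary in $\R^{n+1}$ lies on one side of another and meets it, they coincide.
\item Each component $E_\pm$ of $\R^n\setminus\cC$ contains a smooth, $O(p+1)\times O(q+1)$-invariant minimizing boundary $S_\pm$ which every ray of $E_\pm$ meets once, transversally. Outside a ball, $S_\pm$ is the normal graph over $\cC$ of $\pm r^{-\gamma}+O_\infty(r^{-\gamma-\theta})$ for some $\theta>0$. Here the normal of $\cC$ points into $E_+$.
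\item The eigenvalues of $-\Delta_\Gamma$ are $\sigma(\sigma+\kappa)$ with $\sigma=0$, $\sigma=\gamma$, $\sigma=1+\gamma$ or $\sigma>1+\gamma$. An eigenfunction $\phi$ gives the Jacobi fields $r^{\sigma-\gamma}\phi$ and $r^{-\sigma-\gamma'}\phi$ of $\cC$. Those of degree $0$ and $1$ are generated by translations and rotations.
\end{enumerate}
\end{prop}

\begin{proof}
(i) is the standard decay estimate in a ball where $u$ has a sign. For (ii) see \cite{Mo,CC}, for (iii) see \cite{Sa,Wa}, and for (iv) see \cite{DG,Fa}. Item (v) is the maximum principle of \cite{Si87}. For (vi) and (vii) see \cite{HS}, \cite[Proposition 2.7]{SS} and the summary in \cite[section 2]{ESp}.
\end{proof}

Let $\tau$ be the $(1+\gamma)$-homogeneous function on $\R^n$ which is $\pm1$ on $S_\pm$ and $0$ on $\cC$. Its level sets are called \emph{leaves}. On $S_\pm$ the function $J=|x\cdot N|$ is a Jacobi field with $J\simeq r^{-\gamma}$, and Euler's identity gives $|\nabla\tau|=(1+\gamma)/J$. Hence
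\begin{equation}\label{tau}
|\nabla\tau|\le Cr^\gamma,\qquad|\tau|\simeq r^\gamma\dist(x,\cC),\qquad\tau(z+sN(z))=(1+o(1))s|z|^\gamma,
\end{equation}
the last for $z\in\cC$ and $s/|z|\to0$. The principal curvatures of $S_\pm$ along the orbits have moduli $|N'|/|x'|$ and $|N''|/|x''|$, so that
\begin{equation}\label{Alow}
|A|^2\ge r^{-2}\quad\text{on }S_\pm .
\end{equation}

\subsection{Reduction}

\begin{defn}[Centered solutions]
A solution of \eqref{AC}, \eqref{mono} is \emph{centered} if $Z/\rho\to\bC$ as $\rho\to\infty$ and $|\tau|\le CR^{k_0}$ on $Z$ away from the axis.
\end{defn}

Proposition \ref{center} will show that each solution in the Main Theorem becomes centered after a horizontal translation. It is then enough to prove the following.

\begin{mainstar}
For each centered solution there is $a\ne0$ such that
\begin{equation}\label{Flim}
\rho^{-1-\gamma}F(\rho x)\to\tau(x)/a\quad\text{locally uniformly as }\rho\to\infty .
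\end{equation}
Two centered solutions with the same $a$ differ by a vertical translation.
\end{mainstar}

Indeed, \eqref{Flim} is unaffected by translations, so (i) and (ii) follow. For (iii), let $u$ be centered with $u(0)=0$. The functions $u(Ox,y)$ with $O\in O(p+1)\times O(q+1)$, and $-u(x'',x',-y)$ if $p=q$, are centered solutions with the same $a$. They are vertical translates of $u$ that vanish at the origin, and so they equal $u$.

\section{The equation of the nodal set}\label{sec:eq}

\begin{lem}[Stability of the profile]\label{ode}
There are $c,C>0$ such that if $U_1,U_2\in C^2([-T,T])$ vanish at $0$ and $|U_i-g|\le c$, then
\[
\sup|U_1-U_2|\le C\sup\big|(U_1''-W'(U_1))-(U_2''-W'(U_2))\big|+C\max_{t=\pm T}|U_1-U_2| .
\]
\end{lem}

\begin{proof}
With $\epsilon=1/20$, the function $\omega=g'+\epsilon g-\epsilon^2$ lies between two positive constants on $[0,\infty)$. There
\[
\omega''-W''(g)\omega=-2\epsilon g^3-\epsilon^2(1-3g^2)
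\]
is bounded above by a negative constant. The difference $U_1-U_2$ solves a linear equation whose potential is uniformly close to $W''(g)$. Apply the maximum principle to $(U_1-U_2)/\omega$ on $[0,T]$, and argue symmetrically on $[-T,0]$.
\end{proof}

\begin{prop}[Equation of the nodal set]\label{eff}
Let $\rho=\rho_j\to\infty$ and $(Z-X_j)/\rho\to M$. The convergence is smooth near the regular points of $M$. Consider the part of $Z$ corresponding to a compact set of regular points, and put $U(z,t)=u(z+tN(z))$ for $|t|\le T:=\log^2\rho$, with $N$ pointing into $\{u>0\}$. Then
\begin{align}
|\nabla^k(H+c_*\tr A^3)|&\le C_k\rho^{-19/4-k}\quad\text{for all }k\geq 0,\label{Heq}\\
U_{tt}-W'(U)&=t|A|^2g'+O(\rho^{-11/4}),\label{Ueq}
\end{align}
where $c_*=\int t^2g'^2/\int g'^2$.
\end{prop}

\begin{proof}
Write $\phi=\cO(m)$ if $|\nabla^k\partial_t^l\phi|\le C\rho^{-m-k+\epsilon}$ for all $k,l$ and all $\epsilon>0$. Lemma \ref{reg} gives the smooth convergence, $A=\cO(1)$ and $U=\cO(0)$. By interpolation, a function of class $\cO(0)$ is of class $\cO(m)$ as soon as the bounds with $k=l=0$ hold.

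Let $\Delta_t$ be the Laplacian of the parallel hypersurface at distance $t$. Its mean curvature is
\[
H_t=H+t|A|^2+t^2\tr A^3+t^3\tr A^4+\cO(5),
\]
and \eqref{AC} reads
\begin{equation}\label{fermi}
U_{tt}-W'(U)=H_tU_t-\Delta_tU .
\end{equation}
At $t=\pm T$, both $1-|U|$ and $U_t$ are smaller than every power of $1/\rho$. Multiplying by $U_t$ and integrating, we get
\begin{equation}\label{flux}
\int_{-T}^TH_tU_t^2\,dt=\int_{-T}^T(\Delta_tU)U_t\,dt+\cO(5).
\end{equation}
As $\int U_t^2\ge c$, this gives $H=\cO(2)$. By \eqref{fermi} and Lemma \ref{ode}, $U-g=\cO(2)$. Since $\int tg'^2=0$, a second use of \eqref{flux} gives $H=\cO(3)$. Now \eqref{fermi} yields \eqref{Ueq} with error $\cO(3)$.

The function $-U(z,-t)$ satisfies the same relation. By Lemma \ref{ode}, the part $U^e$ of $U$ that is even in $t$ is therefore $\cO(3)$. It follows that $\int tU_t^2$ and $\int t^3U_t^2$ are $\cO(3)$. Since $\Delta_tU=\Delta_t(U-g)$, it also follows that
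\[
\int(\Delta_tU)U_t=\int\Delta_0(U-g)\,g'+\cO(5)=\int(\Delta_0U^e)g'+\cO(5)=\cO(5).
\]
Thus \eqref{flux} becomes $H\int g'^2+\tr A^3\int t^2g'^2=\cO(5)$.
\end{proof}

If $p\ne q$, then $\tr A^3\ne0$ on $\bC$. We correct this by a change of variables. Let $Y$ be a smooth $(-1)$-homogeneous vector field on $\R^n\setminus\{0\}$ whose normal component on $\cC$ is $\frac12c_*r^2\tr A^3$, a constant multiple of $r^{-1}$. Fix a diffeomorphism $\Xi$ of $\R^n$ equal to $x+Y(x)$ outside a ball, and let
\[
\Sigma=\{(\Xi(x),y):(x,y)\in Z\}.
\]
This is again an entire graph. Its rescalings have the same limits as those of $Z$.

\begin{lem}[The corrected equation]\label{corr}
There is a smooth function $G$, independent of $u$, such that $G(x/r,N,rA)=0$ on $\bC$ and the following holds. If $\rho_j\to\infty$ and $(\Sigma-(0,y_j))/\rho_j\to M$, the convergence is smooth near the regular points of $M$ off the axis. At the corresponding points of $\Sigma$, for either orientation,
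\begin{equation}\label{G}
H=r^{-3}G(x/r,N,rA)+O_\infty(r^{-19/4}).
\end{equation}
\end{lem}

\begin{proof}
After rescaling by $\rho_j$ the map $\Xi$ is $\mathrm{id}+\rho_j^{-2}Y$. So it changes the mean curvature of $Z$ by $r^{-3}G_1(x/r,N,rA)+O_\infty(r^{-5})$, where the first term is the first variation of $H$ along $Y$. On $\bC$ this variation is $L(Y\cdot N)=c_*\tr A^3$, because $Lr^{-1}=2r^{-3}$. Take $G=G_1-c_*\tr(rA)^3$ and use \eqref{Heq}.
\end{proof}

Arguing by contradiction, we see that these estimates are uniform on any set of points such that every divergent sequence in it has a subsequence as in the lemma, with $\rho_j=r_j$.

We will often subtract two copies of \eqref{G}, one of which may be the equation of $\bC$ itself. Suppose the two hypersurfaces are normal graphs of small functions of size $O_\infty(\omega r)$ over $\bC$, or over one of the two. Then the difference $v$ of these functions solves
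\begin{equation}\label{lin}
\tilde Lv:=Lv+b_2*\nabla^2v+r^{-1}b_1\cdot\nabla v+r^{-2}b_0v=O_\infty(r^{-19/4}),\qquad b_i=O_\infty(\omega+r^{-2}).
\end{equation}

\section{First estimate on the nodal set}\label{sec:first}

\begin{prop}[Centering]\label{center}
Each solution as in the Main Theorem has a centered horizontal translate.
\end{prop}

\begin{proof}
Put $\beta=\gamma-k_0=(\gamma-1)/2$.

\step1{Every blow-down is $O\cC\times\R$ for a rotation $O$.}
The blow-downs form a compact connected set, and those of the stated form are a non-empty closed subset. By Proposition \ref{known}(iv) and Allard's theorem, a blow-down near $O\cC\times\R$ is the cylinder over a cone whose link is smoothly close to $O\Gamma$. All Jacobi fields of $\Gamma$ in the sphere come from rotations. By the implicit function theorem the link is thus a rotation of $\Gamma$, and the subset is also open.

\step2{The vertical component $\nu>0$ of the normal of $Z$ satisfies $\nu+R|\nabla\nu|\le CR^{-1-\beta}$ away from the axis.}
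Let $m(\rho)=\rho^{-3}+\max_{Z\cap\{r=\rho,\,y=0\}}\nu$, and let $\rho_j\to\infty$. After passing to a subsequence and rotating, $Z/\rho_j$ is off the axis the graph over $\bC$ of a function $w_j\to0$. The derivative $\partial_yw_j$ has a sign, and its modulus is $\nu$ times a factor tending smoothly to $1$. Differentiating \eqref{Heq} in $y$, we see that it solves a linear equation with right-hand side $O(\rho_j^{-15/4})$, whose coefficients tend to those of $L$.

By the Harnack inequality and Schauder estimates, a subsequence of $\nu(\rho_j\cdot)/m(\rho_j)$ converges smoothly off the axis to $r^{-\gamma}h$. Here $h\ge0$, $\cL h=0$, and $h\le1$ on $\{r=1,y=0\}$. In particular $\nu+R|\nabla\nu|\le Cm(R)$ away from the axis.

For $K\ge1$ let $h_K$ be the maximum of $h$ on $\{r=K,y=0\}$. By the Harnack inequality, $h\ge ch_K$ on $\{r=K,|y|\le K\}$, with $c$ independent of $K$. The function
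\[
P=\frac{K^2+r^2-(2+\kappa)y^2}{2K^2}
\]
solves $\cL P=0$. On $\{r\le K\}$ it is at most $1$, and it is non-positive where $|y|=K$. Since $\cL r^{-\kappa}=0$, the maximum principle gives $h+\eta r^{-\kappa}\ge ch_KP$ on $\{0<r\le K,|y|\le K\}$ for every $\eta>0$. Hence $h_K\le2/c$.

We conclude that $\limsup_{\rho\to\infty}m(K\rho)/m(\rho)\le CK^{-\gamma}$. As $1+\beta<\gamma$, fixing a large $K$ and iterating gives $m(\rho)\le C\rho^{-1-\beta}$.

\step3{The slice $Z_0=\{x:(x,0)\in Z\}$ satisfies $\dist(x,\cC_\infty)\le Cr^{-\beta}$ far out, for a congruent copy $\cC_\infty$ of $\cC$.}
Let $e$ be the unit tangent vector of $Z$ orthogonal to the slice. Then $H_Z=\sqrt{1-\nu^2}H_{Z_0}+A(e,e)$ and $\sqrt{1-\nu^2}|A(e,e)|\le|\nabla\nu|$. By Step 2 and \eqref{Heq},
\begin{equation}\label{Hslice}
|H_{Z_0}|\le Cr^{-2-\beta}.
\end{equation}
For large $j$, choose among the congruent copies of $\cC$ with vertex in $\overline B_{2^j}$ a copy $\cC_j$ minimizing
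\[
e_j=\max\{\dist(x,\cC_j):x\in Z_0,\ 2^{j-1}\le|x|\le2^{j+1}\}.
\]
By Step 1, $e_j$ and the vertex of $\cC_j$ are $o(2^j)$. A Killing field tangent to $\cC$ on an annulus is tangent to it everywhere. So a nearby copy of $\cC$ is its image under a rigid motion whose size is controlled by the distance of the two on that annulus. Consequently $\cC_{j+1}=I_j\cC_j$ for rigid motions $I_j$ with
\begin{equation}\label{Ij}
|I_jx-x|\le C(e_j+e_{j+1})(1+2^{-j}|x|).
\end{equation}

Suppose that $2^{\beta j}e_j$ is unbounded. For $\eta>0$ let $j$ maximize $e_j/(2^{-\beta j}+\eta2^j)$. As $\eta\to0$ we get
\[
j\to\infty,\qquad 2^{\beta j}e_j\to\infty,\qquad e_{j+i}\le e_j\max(2^{-\beta i},2^i).
\]
Write $Z_0$ as a graph over $\cC_j$, rescale the variable by $2^j$, and divide the height by $e_j$. By \eqref{Hslice}, \eqref{Ij} and elliptic estimates, a subsequence converges in $C^1_{\rm loc}$ to a Jacobi field $v$ on $\cC\setminus\{0\}$ with
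\[
|v|\le C\big(r^{-\beta}+r(1+|\log r|)\big).
\]
By Proposition \ref{known}(vii), the only degrees in $[-\beta,1]$ are $0$ and $1$, and $v$ is the normal part of a Killing field. Moving $\cC_j$ along that field reduces the distance in the definition of $e_j$ to $o(e_j)$. This contradicts the choice of $\cC_j$.

So $e_j\le C2^{-\beta j}$. By \eqref{Ij} the cones $\cC_j$ converge to a cone $\cC_\infty$ as claimed.

\step4{Conclusion.}
Since $\bC$ is a blow-down, $\cC_\infty$ is a translate of $\cC$, and we may assume $\cC_\infty=\cC$. By Step 1, $Z/\rho\to\bC$. Away from the axis $Z$ is thus a graph over $\bC$. Its height is $O(r^{-\beta})$ on $\{y=0\}$, and the $y$-derivative of the height is $O(R^{-1-\beta})$. Integrating in $y$ and using \eqref{tau}, we obtain $|\tau|\le CR^{\gamma-\beta}=CR^{k_0}$.
\end{proof}

From now on all solutions are centered. By \eqref{tau}, the bound $|\tau|\le CR^{k_0}$ away from the axis holds on $\Sigma$ as well.

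\section{A comparison principle without information near the axis}\label{sec:comp}

\begin{lem}[Sub- and supersolutions on the leaves]\label{Phi}
For $b\in(0,\gamma')\setminus\{\gamma\}$ there is a smooth, positive, $(-b)$-homogeneous function $\Phi_b$ on $\R^n\setminus\{0\}$ such that $(\gamma-b)L\Phi_b\ge cr^{-b-2}$ on every leaf.
\end{lem}

\begin{proof}
On $\cC$ we have $Lr^{-b}=(b-\gamma)(b-\gamma')r^{-b-2}$. So $r^{-b}$ satisfies the inequality on $\cC$, and on $S_\pm$ outside a compact set. Let $\zeta\in C_c^\infty(S_\pm)$ be invariant, non-negative and large on that set.

Let $s\ge0$ be arclength on the profile curve of $S_\pm$. Let $\varpi(s)$ be $J^2$ times the area of the orbit, so that $\varpi\simeq r^{1+\kappa}$ for large $r$. The bounded non-decreasing function
\[
\xi(s)=\int_0^s\frac1{\varpi(t)}\int_0^t\frac{\varpi\zeta}J\,dt'\,dt
\]
satisfies $L(J\xi)=\zeta$. Put $\psi=J\xi$ if $b<\gamma$, and $\psi=J(\xi(\infty)-\xi)$ if $b>\gamma$. Then $\psi\ge0$, the function $r^{-b}+\psi$ satisfies the inequality on all of $S_\pm$, and $\psi+r|\nabla\psi|=o(r^{-b})$. Cutting off $\psi$ at a large radius therefore preserves the inequality. The homogeneous extension of the result equals $r^{-b}$ in a conical neighborhood of $\cC$, and so it is smooth.
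\end{proof}

\begin{prop}[Estimates extend to the axis]\label{comp}
Let $0\le k\le k_0$. If $|\tau|\le CR^k$ on $\Sigma$ away from the axis, then $|\tau|\le C(1+R)^k$ on all of $\Sigma$.
\end{prop}

\begin{proof}
Suppose the conclusion fails.

\step1{Choice of scales.}
Since $\Sigma/\rho\to\bC$, we have $\tau=o(R^{1+\gamma})$ on $\Sigma$. So $|\tau|/((1+R)^k+j^{-1}(1+R)^3)$ attains its maximum on $\Sigma$ at a point $X_j=(x_j,y_j)$, and these maxima tend to infinity. Put $\rho=|X_j|$ and $\ell^{1+\gamma}=|\tau(x_j)|$, omitting the index $j$. We assume $\tau(x_j)>0$; otherwise exchange $E_+$ and $E_-$. Then
\[
\ell\to\infty,\qquad\ell/\rho\to0,\qquad\ell^{1+\gamma}/\rho^k\to\infty,\qquad|\tau|\le27\ell^{1+\gamma}\text{ on }\Sigma\cap B_{3\rho}.
\]
By the hypothesis we can let $\delta=\delta_j\to0$ so slowly that $D:=\delta\rho/\ell\to\infty$ and
\begin{equation}\label{lateral}
|\tau|=o(\ell^{1+\gamma})\quad\text{on }\Sigma\cap B_{3\rho}\cap\{r\ge\delta\rho\}.
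\end{equation}

\step2{A perturbed leaf.}
Orient $S_+$ by $x\cdot N>0$. Let $\chi$ be a cut-off function equal to $1$ on $[0,4]$ and $0$ on $[8,\infty)$. Let $\tilde S$ be the normal graph over $S_+$ of
\[
\varphi=\eta\big(\Phi_{\gamma+1/2}-D^{-\gamma}\chi(r/D)\big)=O_\infty(\eta r^{-\gamma}),
\]
where $\eta>0$ is small and independent of $j$. On $\tilde S$ we have $\frac12\le\tau\le2$. Its support function $\tilde J=z\cdot N$ satisfies $\tilde J\simeq|z|^{-\gamma}$ and $|\nabla\tilde J|\le C|z|^{-\gamma-1}$. So $\tilde S$ is again a radial graph over $E_+$.

Its mean curvature is $L\varphi+O(\eta^2r^{-2\gamma-3})$. By Lemma \ref{Phi} and \eqref{Alow}, we can fix $\eta$ so that
\begin{equation}\label{Htilde}
H_{\tilde S}(z)\le-c|z|^{-\gamma-5/2}-cD^{-\gamma}|z|^{-2}\quad\text{for }|z|\le2D .
\end{equation}
Let $\Lambda$ be the continuous $1$-homogeneous function which is $1$ on $\tilde S$ and $0$ outside $E_+$.

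\step3{Touching $\Sigma$.}
Let $m$ be the maximum of $\Lambda(x)/\ell-32(y-y_j)^2/\rho^2$ on $\Sigma\cap\{r\le\rho,\ |y-y_j|\le\rho\}$, attained at a point $P$. On this set $\Lambda\le8\ell$, and $\Lambda(x_j)\ge\ell/2$. Hence $\frac12\le m\le8$. At $P$ we have $|y-y_j|\le\rho/2$ and, by \eqref{lateral}, $r<\delta\rho$. Thus the hypersurface
\[
\cB=\{(\lambda(y)z,y):z\in\tilde S\},\qquad\lambda(y)=\ell\big(m+32(y-y_j)^2/\rho^2\big),
\]
touches $\Sigma$ at $P=(\lambda z,y)$, and $s:=|z|\in[c,2D]$.

We orient both hypersurfaces towards increasing $\Lambda$. On that side of $\cB$ there is a ball of radius $cr(P)$ which is tangent at $P$ and does not meet $\Sigma$. Rescale by $r(P)\simeq\ell s\to\infty$. At the limit of $P$, the limiting minimizing boundary has a tangent cone contained in a half-space, so this point is regular. Hence \eqref{G} holds at $P$, with $r|A_\Sigma|\le C$.

At $P$ we have $A_\cB\ge A_\Sigma$. For large $r$, the expression $\tr A-r^{-3}G(x/r,N,rA)$ is increasing in $A$ on $\{r|A|\le C\}$. Moreover the data $(x/r,N,rA)$ of $\cB$ are within $Cs^{-1-\gamma}$ of those of $\bC$, where $G$ vanishes. Since $\gamma\le2$, it follows that
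\begin{equation}\label{lower}
H_\cB(P)\ge-Cr^{-3}s^{-1-\gamma}-Cr^{-19/4}\ge-C\ell^{-3}s^{-\gamma-5/2}.
\end{equation}

\step4{The mean curvature of the barrier.}
Regarding $y$ as time, the slices $\lambda\tilde S$ move with normal velocity $V=\lambda'\tilde J=o(1)$. Along normal trajectories, $\dot V=\lambda''\tilde J-\lambda^{-1}\lambda'^2z\cdot\nabla\tilde J$. So
\[
|\dot V|\le C\ell\rho^{-2}s^{-\gamma}=C\ell^{-1}\delta^2D^{-2}s^{-\gamma}\le C\ell^{-1}\delta^2D^{-\gamma}s^{-2},
\]
where we used $s\le2D$ and $\gamma\le2$. Writing $\cB$ as a graph over the tangent plane of the slice times $\R$, and using \eqref{Htilde} and $\delta\to0$, we find
\[
H_\cB(P)=\frac{H_{\tilde S}(z)}{\lambda(1+V^2)^{1/2}}+\frac{\dot V}{(1+V^2)^{3/2}}\le-c\ell^{-1}s^{-\gamma-5/2}.
\]
As $\ell\to\infty$, this contradicts \eqref{lower}.
\end{proof}

\section{The expansion of the nodal set}\label{sec:exp}

\begin{lem}[The graphical region]\label{graph}
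Let $0\le k\le k_0$ and $|\tau|\le C(1+R)^k$ on $\Sigma$. For large $K$ there is a function $w$ on
\[
\Omega_k=\bC\cap\{R\ge K,\ r^{1+\gamma}\ge KR^k\}
\]
whose normal graph lies in $\Sigma$ and, far out, contains $\Sigma\cap\{r^{1+\gamma}\ge2KR^k\}$. It satisfies
\begin{equation}\label{Lw}
w=O_\infty(R^kr^{-\gamma}),\qquad|Lw|\le C\big(R^kr^{-1-\gamma}+r^{-3/4}\big)R^kr^{-\gamma-2}.
\end{equation}
\end{lem}

\begin{proof}
Let $X_j\in\Sigma$ with $R_j\to\infty$ and $R_j^kr_j^{-1-\gamma}\to0$. Every limit of $(\Sigma-(0,y_j))/r_j$ is a non-empty minimizing boundary on which $\tau=0$, so it is $\bC$. By Lemma \ref{corr} the convergence is smooth off the axis.

For large $K$, therefore, $\Sigma$ is a single small graph over a full annular piece of $\bC$ of size $r$ around each of its points near $\Omega_k$. Starting in $\{r\ge R/2\}$ and moving horizontally towards the axis, we cover $\Omega_k$ by such pieces.

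The bound for $|w|$ follows from \eqref{tau}. The bounds for its derivatives follow from \eqref{lin} and Schauder estimates. Using \eqref{lin} once more, now with $\omega=R^kr^{-1-\gamma}$, gives the bound for $Lw$.
\end{proof}

Far out, $\Omega_k$ contains $\Omega:=\bC\cap\{r\ge R^{3/4}\}$. On $\Omega$ the bracket in \eqref{Lw} is at most $CR^{-1/2}$.

\begin{lem}[Expansion of almost Jacobi fields]\label{expand}
Let $0\le k\le k_0$. Suppose that far out in $\Omega$
\[
|v|+r|\nabla v|\le CR^kr^{-\gamma},\qquad|Lv|\le CR^{k-1/2}r^{-\gamma-2}.
\]
Then there are $a,b\in\R$ such that $e=v-(ay+b)r^{-\gamma}$ satisfies $|e|+R|\nabla e|\le CR^{k-1/10-\gamma}$ away from the axis.
\end{lem}

\begin{proof}
\mbox{}
\step1{Separation of variables.}
Write $(r,y)=R(\sin\vartheta,\cos\vartheta)$. Let $\|\cdot\|$ be the $L^2$-norm on $(0,\pi)\times\Gamma$ with weight $\sin^{1+\kappa}\vartheta$. By \eqref{cL}, $R^2\cL=R^2\partial_R^2+(2+\kappa)R\partial_R-\mathcal A$, where
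\[
-\mathcal A=\partial_\vartheta^2+(1+\kappa)\cot\vartheta\,\partial_\vartheta+\sin^{-2}\vartheta\,\Delta_\Gamma .
\]
Let $\phi,\sigma$ be as in Proposition \ref{known}(vii), and let $P_l$ be the Gegenbauer polynomial of degree $l$ and index $\sigma+(1+\kappa)/2$. Then $\sin^\sigma\!\vartheta\,P_l(\cos\vartheta)\phi$ is an eigenfunction of $\mathcal A$ with eigenvalue $d(d+1+\kappa)$, where $d=\sigma+l$. By completeness of the Gegenbauer polynomials, these functions give an orthonormal basis $(\varphi_i)$, with degrees $d_i$. The only degrees below $\gamma$ are $0$ and $1$, and they belong to $1$ and $\cos\vartheta$.

Integrating $(\sin^\kappa\vartheta\cos\vartheta)'=\kappa\sin^{\kappa-1}\vartheta-(1+\kappa)\sin^{\kappa+1}\vartheta$ against $\varphi^2$ gives, for finite sums $\varphi=\sum c_i\varphi_i$, the Hardy inequality
\begin{equation}\label{hardy}
\|\varphi/\sin\vartheta\|^2\le C(\|\partial_\vartheta\varphi\|^2+\|\varphi\|^2)\le C\sum(1+d_i)^2c_i^2 .
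\end{equation}

\step2{Cutting off near the axis.}
Let $h=\chi r^\gamma v$. Here $\chi=O_\infty(1)$ vanishes on a large ball and on $\{r\le R^{3/4}\}$, and equals $1$ far out in $\{r\ge2R^{3/4}\}$. Then
\[
|\cL h|\le CR^kr^{-2}\big(R^{-1/2}+\mathbf 1_{\{r\le2R^{3/4}\}}\big).
\]
Since $\kappa\ge1$, this implies $\|\sin\vartheta\,R^2\cL h\|\le CR^{k-1/8}$. Let $h_i(t)$ and $f_i(t)$ be the coefficients of $h$ and $R^2\cL h$ at $R=e^t$. They vanish for $t\le0$, and by duality with \eqref{hardy},
\[
h_i''+(1+\kappa)h_i'-d_i(d_i+1+\kappa)h_i=f_i,\qquad\Big(\sum\frac{f_i^2}{(1+d_i)^2}\Big)^{1/2}\le Ce^{(k-1/8)t}.
\]

\step3{Solving for the coefficients.}
Let $d_i\ge\gamma$. As $h_i=O(e^{kt})$ and $k<\gamma$, we have $h_i=-\mathcal G_i*f_i$ with
\[
\mathcal G_i(t)=\frac{\min(e^{d_it},e^{-(d_i+1+\kappa)t})}{2d_i+1+\kappa}\le\frac{\min(e^{\gamma t},e^{-2t})}{1+d_i}.
\]
By Minkowski's inequality, these coefficients together have $\ell^2$-norm at most $Ce^{(k-1/8)t}$. For $d_i\in\{0,1\}$, variation of constants gives $h_i=c_ie^{d_it}+O(te^{(k-1/8)t})$.

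Thus $\|h-ay-b\|\le CR^{k-1/10}$ for suitable $a,b$. Interior estimates finish the proof.
\end{proof}

\begin{prop}[Expansion of $\Sigma$]\label{expansion}
We have $|\tau|\le C(1+R)$ on $\Sigma$. There is $a\ne0$ such that away from the axis
\begin{equation}\label{wexp}
w=ayr^{-\gamma}+O(R^{9/10-\gamma}),\qquad\partial_yw=ar^{-\gamma}+O(R^{-1/10-\gamma}).
\end{equation}
\end{prop}

\begin{proof}
Call $k\in[0,k_0]$ admissible if $|\tau|\le C(1+R)^k$ on $\Sigma$. By Proposition \ref{comp}, $k_0$ is admissible. If $k$ is admissible, then Lemmas \ref{graph} and \ref{expand}, together with \eqref{tau} and Proposition \ref{comp}, show that $\max(1,k-1/10)$ is admissible. So $1$ is admissible, and Lemma \ref{expand} gives \eqref{wexp}.

Suppose $a=0$. Then the coefficient of $yr^{-\gamma}$ vanishes in every further use of Lemma \ref{expand}, and the same argument leads from $k\le1$ to $\max(0,k-1/10)$. Hence $\tau$ is bounded on $\Sigma$. This is impossible, since $\Sigma$ is a graph over all of $\R^n$.
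\end{proof}

\section{The nodal set near the axis}\label{sec:neck}

We will use the following maximum principle on closed subsets $\cT$ of $\bC$ or $\Sigma$ contained in $\{1\le r\le|y|\}$. Suppose an elliptic operator $\tilde L$ admits a function $\Psi_*\ge c|y|^2$ with $\tilde L\Psi_*<0$. Then
\begin{equation}\label{PL}
\tilde L\psi\ge0\text{ and }\psi\le C|y|\text{ in }\cT,\quad\psi\le0\text{ on }\partial\cT\qquad\Longrightarrow\qquad\psi\le0 .
\end{equation}
Indeed, $\psi/\Psi_*$ would otherwise have a positive interior maximum, which is impossible.

\begin{prop}[Cross sections]\label{neck}
Let $y_j\to\pm\infty$ and $\ell_j=|y_j|^{1/(1+\gamma)}$. Then $(\Sigma-(0,y_j))/\ell_j$ converges locally smoothly to $\{\tau=\pm a\}\times\R$. Moreover $r\ge cR^{1/(1+\gamma)}\geq cR^{1/3}$ far out on $\Sigma$, and \eqref{Flim} holds.
\end{prop}

\begin{proof}
\mbox{}
\step1{The expansion holds down to the scale $\ell=|y|^{1/(1+\gamma)}$.}
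Let $\cT=\Omega_1\cap\{r\le\delta|y|\}$ and
\[
\Psi=|y|r^{-\gamma}(\ell/r)^{1/10},\qquad\Psi_*=|y|^5r^{-\gamma-1/10}.
\]
For small $\delta$, \eqref{cL} gives $L\Psi\le-cr^{-2}\Psi$ and $L\Psi_*<0$ in $\cT$. The function $e=w-ayr^{-\gamma}$ satisfies $|Le|\le Cr^{-2}\Psi$ by \eqref{Lw} with $k=1$.

On $\partial\cT$ we have $|e|\le C\Psi$. This follows from \eqref{wexp} where $r=\delta|y|$, from \eqref{Lw} where $r^{1+\gamma}=KR$, and from compactness where $R=K$. Applying \eqref{PL} to $\pm e-C\Psi$ gives
\begin{equation}\label{inner}
|r^\gamma w-ay|\le C|y|(\ell/r)^{1/10}\quad\text{in }\cT .
\end{equation}

\step2{Identification of the limit.}
Let $M$ be a limit of $(\Sigma-(0,y_j))/\ell_j$. It is non-empty by Lemma \ref{graph}, and $\tau$ is bounded on it. By \eqref{inner} and \eqref{tau}, $\tau\to\pm a$ on $M$ as $r\to\infty$, uniformly in $y$.

Suppose $b=\sup_M\tau>\pm a$. Then a limit of vertical translates of $M$ lies in $\{\tau\le b\}$ and meets $\{\tau=b\}\times\R$. By Proposition \ref{known}(v) it equals that cylinder, contradicting its behavior as $r\to\infty$. The infimum is treated in the same way. So $M=\{\tau=\pm a\}\times\R$. This hypersurface is smooth and avoids the axis, which gives the smooth convergence and the lower bound for $r$.

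\step3{Proof of \eqref{Flim}.}
Let $x_j\to x$ and $\rho_j\to\infty$. By the lower bound for $r$, the numbers $\rho_j^{-1-\gamma}F(\rho_jx_j)$ are bounded. Let $\mu$ be a limit of them. If $\mu\ne0$, Step 2 gives $\tau(x)=a\mu$. If $\mu=0$, the bound $|\tau|\le C(1+R)$ gives $\tau(x)=0$.
\end{proof}

\section{Proof of Main Theorem* via comparison at infinity and sliding}\label{sec:slide}

It remains to prove uniqueness. Let $u$ and $\hat u$ be centered solutions with the same $a$. Objects belonging to $\hat u$ carry a hat. We fix $\epsilon=1/40$.

\step1{An equation for the difference of the nodal sets.}
Let $X_j\in\Sigma$ with $R_j\to\infty$. Along a subsequence, $(\Sigma-(0,y_j))/r_j$ and $(\hat\Sigma-(0,y_j))/r_j$ converge to the cylinder over \emph{the same} leaf, smoothly off the axis. This follows from Proposition \ref{neck} if $r_j^{1+\gamma}/R_j$ is bounded, and from Lemma \ref{graph} if it tends to infinity.

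So far out $\hat\Sigma$ is the normal graph over $\Sigma$ of a function $f$ with $r^{j-1}|\nabla^jf|\to0$ for each $j$. By \eqref{lin},
\begin{equation}\label{feq}
|\tilde Lf|\le Cr^{-19/4},
\end{equation}
and the coefficients $b_i$ of $\tilde L$ tend to zero at infinity. We orient $\Sigma$ like $\bC$. Over $\Omega$, the functions $f$ and $\hat w-w$ then have the same sign and comparable size.

Let $\Psi_s^\pm=|y|^s\Phi_{\gamma\pm\epsilon}$. For each fixed $s\in\R$, if $\delta$ is small and $K$ is large, then
\begin{equation}\label{barrier}
\tilde L\Psi_s^+\le-cr^{-2}\Psi_s^+,\qquad\tilde L\Psi_s^-\ge0\qquad\text{on }\cT=\Sigma\cap\{r\le\delta|y|,\ |y|\ge K\}.
\end{equation}
To see this, rescale by $r_j$ at points with $|y_j|\to\infty$ and $r_j/|y_j|\to0$. The factor $|y/y_j|^s$ tends smoothly to $1$, and $\tilde L$ tends to the Jacobi operator of the cylinder over a leaf. So Lemma \ref{Phi} applies. In particular \eqref{PL} is available with $\Psi_*=\Psi_5^+$.

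\step2{Matching the constant term.}
Suppose that $|\hat w-w|\le CR^{k-\gamma}$ away from the axis for some $k\in[0,9/10]$. By \eqref{wexp} this is true for $k=9/10$. In view of \eqref{feq} and \eqref{barrier}, we may apply \eqref{PL} to $\pm f-C\Psi_{k+\epsilon}^+$. We obtain
\begin{equation}\label{fup}
|f|\le CR^{k+\epsilon}r^{-\gamma}\quad\text{far out on }\Sigma .
\end{equation}
On $\Omega$, the difference $v=\hat w-w$ solves \eqref{lin} with $\omega=R^{-1/2}$. By \eqref{fup} and Schauder estimates, it satisfies the hypotheses of Lemma \ref{expand} with exponent $k+\epsilon$. Its coefficient of $yr^{-\gamma}$ vanishes, so we may replace $k$ by $\max(0,k-3/40)$.

After finitely many steps $k=0$. One more use of Lemma \ref{expand} gives $\hat w-w=br^{-\gamma}+o(R^{-\gamma})$ away from the axis.

The solutions $\hat u_s(x,y)=\hat u(x,y+s)$ are centered and have the same $a$. By \eqref{wexp}, passing from $\hat u$ to $\hat u_s$ changes $b$ into $b+as$. As $a\ne0$, we may assume after a vertical translation that
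\begin{equation}\label{matched}
\hat w_s-w=asr^{-\gamma}+o(R^{-\gamma})\quad\text{away from the axis, for each }s\in\R .
\end{equation}

\step3{For each $s>0$, the nodal set $\hat Z_s$ lies below $Z$ far out.}
Let $f$ now belong to the pair $u,\hat u_s$. By \eqref{fup} with $k=0$ and $R\le Cr^3$, it is bounded. By \eqref{matched}, $af\ge cR^{-\gamma}$ far out on $\{r=\delta|y|\}$. Consider
\[
\psi=c_1\Psi_{-\epsilon}^--C_1\Psi_{-2\epsilon}^+-af .
\]
If $c_1$ is small and $C_1$ is large, then $\psi\le0$ on $\partial\cT$. Also $\tilde L\psi\ge0$, because $r^{-2}\Psi_{-2\epsilon}^+\ge cr^{-4-7\epsilon}$ dominates the error in \eqref{feq}. By \eqref{PL}, $\psi\le0$. Since $\Psi_{-2\epsilon}^+=o(\Psi_{-\epsilon}^-)$, we conclude that
\[
|f|\ge cR^{-\epsilon}r^{-\gamma}\ge cr^{-9/4}\quad\text{far out on }\Sigma .
\]
The map $\Xi$ is bi-Lipschitz. So $Z$ and $\hat Z_s$ are at finite Hausdorff distance, and
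\begin{equation}\label{sep}
\dist(X,\hat Z_s)\ge cr^{-9/4}\quad\text{far out on }Z .
\end{equation}
In particular the two graphs are ordered outside a ball of $\R^n$. By \eqref{matched}, $\hat w_t-w$ has opposite signs for $t=\pm s/2$ at distant points of $\{y=0\}$. So there are arbitrarily distant $x$ with $|\hat F(x)-F(x)|\le s/2$. Hence it is $\hat Z_s=\{y=\hat F-s\}$ that lies below.

\step4{From nodal sets to solutions.}
Fix $s>0$ and let
\[
\cN=\{u\ge-\tfrac9{10}\}\cap\{\hat u_s\le\tfrac9{10}\}.
\]
We claim that $u<\hat u_s$ far out in $\cN$. Let $d$ and $\hat d$ be the signed distances to $Z$ and $\hat Z_s$, positive above the graphs. On $\cN$ we have $d\ge-C$ and $\hat d\le C$ by Proposition \ref{known}(i). By Step 3, $|d|-|\hat d|$ is bounded, and so is the set $\{d>0>\hat d\}$. Hence $d$ and $\hat d$ are bounded on $\cN$. The ordering and \eqref{sep} then give
\[
\hat d-d\ge cr^{-9/4}\quad\text{far out in }\cN .
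\]

Let $X\in\cN$ be far out, and let $z\in Z$ and $\hat z\in\hat Z_s$ be its nearest points. Proposition \ref{eff} applies to both solutions with $\rho=r(X)$. After rescaling by $\rho$, the two nodal sets are graphs which are bounded in every $C^k$ and differ by $O(1/\rho)$. Also $|z-\hat z|\le C$. Interpolation gives
\[
\big||A|^2(z)-|\hat A|^2(\hat z)\big|\le Cr^{-11/4}.
\]
By \eqref{Ueq} and Lemma \ref{ode}, the profiles $U(z,\cdot)$ of $u$ and $\hat U(\hat z,\cdot)$ of $\hat u_s$ differ by $O(r^{-11/4})$. Since $\hat U_t\ge c$ on bounded intervals,
\[
\hat u_s(X)-u(X)=\hat U(\hat z,\hat d)-U(z,d)\ge cr^{-9/4}-Cr^{-11/4}>0 .
\]

\step5{Sliding.}
Choose $K$ so that $u<\hat u_s$ on $\cN\setminus B_K$. By \eqref{mono} there is a least $t\ge s$ such that $u\le\hat u_t$ on the compact set $\cN\cap\overline B_K$. By monotonicity, $u\le\hat u_t$ on all of $\cN$.

At a point where $u>\hat u_t$, the two values are therefore both below $-9/10$ or both above $9/10$. In these ranges $W''\ge1$. So the bounded function $v=(u-\hat u_t)_+$ satisfies $\Delta v\ge v$ in $\R^{n+1}$, and it vanishes. Thus $u\le\hat u_t$ everywhere.

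If $t>s$, the two solutions touch in $\cN\cap\overline B_K$, and the strong maximum principle gives $u\equiv\hat u_t$. This contradicts Step 3, by which $\hat u_t\ge\hat u_s>0$ far out on $Z$. Hence $t=s$.

We have shown that $u\le\hat u_s$ for every $s>0$, so $u\le\hat u$. The normalization $b=0$ is symmetric in the two solutions, and therefore $u=\hat u$. \qed

\appendix

\section{Application to the solutions of del Pino, Kowalczyk and Wei}\label{app:DKW}

Let $p=q=3$, so that $\gamma=2$. We recall from \cite{DKW} that for each small $\varepsilon>0$ there is a solution $u_\varepsilon$ of \eqref{AC}, \eqref{mono} in $\R^9$ whose nodal set lies within bounded distance of $\{y=\varepsilon^{-1}F_B(\varepsilon x)\}$. Here $F_B$ is a Bombieri--De Giorgi--Giusti solution of the minimal surface equation. It satisfies $F_B=F_0+o(|x|^3)$, where $F_0$ is homogeneous of degree $3$ and vanishes exactly on the Simons cone.

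So the Main Theorem applies to $u_\varepsilon$, and $\alpha(u_\varepsilon)=\varepsilon^2F_0(1,0,\dots,0)$. Exchanging $x'$ and $x''$ reverses the sign of $\alpha$. We conclude that there is $\alpha_0>0$ with the following property:
\begin{center}
\emph{Every solution in the Main Theorem with $p=q=3$ and $|\alpha(u)|<\alpha_0$ is one of the $u_\varepsilon$, up to a translation and the exchange of $x'$ and $x''$.}
\end{center}

\section{Higher regularity of flat layers}\label{app:reg}

\begin{lem}[Estimates of all orders]\label{reg}
In the setting of Proposition \ref{eff}, for all $k,l\ge0$ and $|t|\le\log^2\rho$,
\[
|\nabla^kA|\le C\rho^{-1-k},\qquad|\nabla^k\partial_t^lU|\le C(1+|t|)^k\rho^{-k}.
\]
\end{lem}

\begin{proof}
Fix large integers $k$ and $m>n+1$. By a covering argument it suffices to work near one regular point of $M$, and we may replace $\rho$ by a small multiple depending on $k$ and $m$. Use coordinates $(z,t)\in\R^n\times\R$ in which the tangent plane of $M$ is $\{t=0\}$. Let $D$ denote differentiation in $z$.

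\step1{Flattening the layer.}
By Proposition \ref{known}(iii), $Z\cap\{|z|,|t|<4\rho\}$ is a graph $t=h_0(z)$, with $|h_0|/\rho$ and $|Dh_0|$ as small as we wish. We may assume $u>0$ above it. Modify $u$ for $|t|\ge\rho$ so that it equals $\pm1$ for $\pm t\ge2\rho$. By Proposition \ref{known}(i), this creates errors in \eqref{AC} of size $e^{-c\rho}$ in every $C^j$. We denote all such errors by $\mathcal E$.

By the implicit function theorem there is $h(z)$ close to $h_0(z)$ such that
\[
\phi(z,t)=u(z,h(z)+t)-g(t)\quad\text{satisfies}\quad\int_\R\phi(z,t)g'(t)\,dt=0 .
\]
Put $P=Dh$. All derivatives of $P$ and $\phi$ are bounded, and $\phi$ and its derivatives decay exponentially in $t$. Define
\[
V(z)=(P(z+\cdot),\phi(z+\cdot,\cdot))\in\mathcal X:=H^{m+1}(B_1)\times H^{m+2}(B_1\times\R).
\]
This is a smooth $\mathcal X$-valued function with bounded derivatives. By Proposition \ref{known}(iii) and interpolation, $\eta:=\sup\|V\|_{\mathcal X}$ is as small as we wish.

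\step2{A system with quadratic right-hand side.}
Let $\Pi$ be the projection of $L^2(\R)$ onto the orthogonal complement of $g'$. Projecting \eqref{AC} gives
\begin{equation}\label{B1}
\Delta\phi-W''(g)\phi=\Pi Q_1+\mathcal E,
\end{equation}
where
\[
Q_1=(\dv P)\phi_t+2P\cdot D\phi_t-|P|^2(g''+\phi_{tt})+3g\phi^2+\phi^3 .
\]
Multiplying \eqref{AC} by $u_t$ and integrating in $t$ gives $\dv\int u_tDu\,dt=\mathcal E$. Since $\int g'D\phi\,dt=0$, this means
\begin{equation}\label{B2}
\Big(\int g'^2\Big)\Delta h=\dv Q_2+\mathcal E,\qquad Q_2=\int\big(\phi_tD\phi-(2g'\phi_t+\phi_t^2)P\big)\,dt .
\end{equation}
The map $Q=(Q_1,Q_2)$ is a continuous polynomial from $\mathcal X$ to $H^m(B_1\times\R)\times H^{m+1}(B_1)$, without constant or linear terms.

Let $[\,\cdot\,]_B$ be the $C^{1/2}$-seminorm of the $k$-th $z$-derivatives on a ball $B$. The Leibniz rule and the interpolation inequalities for H\"older norms give, for each ball $B_s\subset B_\rho$ with any center,
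\begin{equation}\label{tame}
[Q(V)]_{B_s}\le C\eta\big([V]_{B_s}+s^{-k-1/2}\big).
\end{equation}

\step3{The linear estimate.}
We claim that for concentric balls
\begin{equation}\label{linest}
[V]_{B_{s/4}}\le C\Theta,\qquad\Theta:=[Q(V)]_{B_s}+s^{-k-1/2}.
\end{equation}
For $s\le100$ this follows from the boundedness of the derivatives of $V$. Otherwise let $z_1,z_1+e\in B_{s/4}$ and write $\mathsf d\psi=|e|^{-1/2}(D^k\psi(\cdot+e)-D^k\psi)$.

Schauder estimates for \eqref{B2} give $[P]_{B_{s/2}}\le C\Theta$. Differentiating \eqref{B2} once, applying $\mathsf d$ and using interior estimates on $B_2(z_1)$, we get $\|\mathsf dP\|_{H^{m+1}(B_1(z_1))}\le C\Theta$.

The function $\psi=\mathsf d\phi$ is orthogonal to $g'$ for each $z$. The spectrum of $-\partial_t^2+W''(g)$ is $\{0,\frac32\}\cup[2,\infty)$, and its kernel is spanned by $g'$. Hence $\int(\psi_t^2+W''(g)\psi^2)\,dt\ge\frac32\int\psi^2dt$. Apply $\mathsf d$ to \eqref{B1} and test with $\zeta^2\psi$, where $\zeta=(e^{-|z-z_1|}-e^{-s/8})_+$. Since $|D\zeta|\le\zeta+e^{-s/8}$, we obtain
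\[
\|\zeta\psi\|_{L^2}\le C\|\zeta\,\mathsf d(\Pi Q_1+\mathcal E)\|_{L^2}+Cs^{n/2}e^{-s/8}\le C\Theta .
\]
Interior estimates now bound $\psi$ by $C\Theta$ in $H^{m+2}(B_1(z_1)\times\R)$. This proves \eqref{linest}.

\step4{Conclusion.}
Let $\mathcal M<\infty$ be the supremum of $s^{k+1/2}[V]_{B_s}$ over all balls with $B_{2s}\subset B_\rho$. Cover such a ball by boundedly many balls of radius $s/8$ and use \eqref{tame} and \eqref{linest}. This gives $\mathcal M\le C\eta\mathcal M+C$, and so $\mathcal M\le C$ for small $\eta$. By interpolation and Sobolev embedding,
\[
|D^jP|+|D^j\partial_t^l\phi|\le C\rho^{-j}\quad\text{in }B_{\rho/2}\times\R,\qquad j\le k,\ l\le m-n .
\]
Solving $g(t)+\phi(z,t)=0$ for $t=h_0-h$ gives $|D^j(h_0-h)|\le C\rho^{-j}$. As $k$ is arbitrary, the bounds for $A$ follow.

Finally, write the normal of $Z$ as $N=(N_z,N_t)$. The point $(z,h_0(z))+tN$ has flattened coordinates
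\[
\bar z=z+tN_z,\qquad\bar t=(h_0-h)(z)+tN_t-t\int_0^1P(z+\theta tN_z)\cdot N_z\,d\theta .
\]
So $|D^j\partial_t^l\bar t|\le C(1+|t|)\rho^{-j}$, and the factor $1+|t|$ can be dropped when $l\ge1$. The bounds for $U=g(\bar t)+\phi(\bar z,\bar t)$ follow from the chain rule.
\end{proof}

\end{document}
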